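\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
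\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dvg}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[From Bogoliubov--de Gennes to Larkin--Ovchinnikov]{From Bogoliubov--de Gennes to Larkin--Ovchinnikov: Exact Stripes Near the Tricritical Point in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the equilibrium states of the two-dimensional BCS model with a contact interaction and a Zeeman field, just below the transition line and near the tricritical point. The model is invariant under all Euclidean motions. We prove that its minimizers are exactly the periodic stripes predicted by Larkin and Ovchinnikov: up to a constant phase, the gap function is real, depends on a single coordinate and vanishes on equidistant parallel lines. The result holds at fixed weak coupling. The competitors have arbitrary size and arbitrary period lattice, and we obtain a stability estimate that is independent of the period. The proof combines trace formulas for Dirac operators on lines, a Liouville argument, a sum-of-squares identity on the circle of critical momenta, and a perturbation lemma for stress-free stripes.
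\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A system governed by homogeneous and isotropic laws may have equilibrium states that are neither. An instability of the homogeneous state can often be detected by linearization. Identifying the state that replaces it is much harder, since a candidate pattern must be compared with every other configuration in an arbitrarily large volume. For continuum models in more than one dimension this has rarely been achieved. We do it here for a model of superconductivity.

In the theory of Bardeen, Cooper and Schrieffer (BCS) \cite{BCS}, superconductivity is described by a complex gap function $\Delta$, which solves the Bogoliubov--de Gennes (BdG) equation. In 1964, Fulde and Ferrell \cite{FF} and Larkin and Ovchinnikov \cite{LO} predicted that a magnetic field acting on the spins can make the equilibrium gap function non-constant. The former proposed a plane wave, and the latter a standing wave with nodal planes. This FFLO phase is expected below a tricritical temperature of about $0.56\,T_c$.

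The spatial structure of the phase has been debated ever since. In one dimension there are explicit solutions \cite{MN}. In higher dimensions one compares trial states made of finitely many plane waves, or solves the equations numerically within a symmetry class. In two dimensions such comparisons favor stripes near the tricritical point \cite{BK} and various crystals at lower temperatures \cite{Shi,MC}.

The mathematical literature concerns different regimes. Without a Zeeman field, the Ginzburg--Landau (GL) functional was derived from BCS theory in \cite{FHSS}; see also \cite{DHM}. Translation invariance of minimizers near $T_c$ was proved for radial interactions in \cite{DGHL}. Frank, Hainzl and Ou Yang \cite{FHO} recently related small solutions of the translation invariant BdG equation, not assumed to be homogeneous, to approximate solutions of the GL equation. With a Zeeman field, the functional restricted to translation invariant states was studied in \cite{FHS} and by Lemm and Roos \cite{LR}, who established a first-order transition. That restriction excludes the FFLO phase.

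Taking \cite{FHO} as a starting point, we ask when a non-constant solution of the translation invariant BdG equation is the equilibrium state, and which solution it is. We work where the GL coefficients change sign. Our answer, stated precisely in Theorems \ref{thm:main} and \ref{thm:stab}, is that the minimizers are exactly the functions
\begin{equation}\label{eq:stripe}
\Delta(x)=e^{i\vartheta}\,\Delta_*(e\cdot x-s),\qquad \vartheta,s\in\R,\quad e\in\mathbb S^1,
\end{equation}
for a single real periodic profile $\Delta_*$ close to a cosine.

\subsection{The Bogoliubov--de Gennes equation}

We use units in which the temperature is $1/(2\pi)$ and the Fermi velocity is $1$. The parameters are
\begin{itemize}
\item the Fermi momentum $k\ge4$, which is proportional to the ratio of chemical potential and temperature, so that large $k$ corresponds to weak coupling;
\item the Zeeman energy $b\in[0,1]$;
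\item a number $\tau\in\R$, the renormalized inverse coupling constant.
\end{itemize}
For $\Delta\in L^\infty(\R^2;\C)$ let
\[
\fh=\frac{-\nabla^2-k^2}{2k},\qquad
\hD=\begin{pmatrix}0&\Delta\\ \overline\Delta&0\end{pmatrix},\qquad
H_\Delta=\begin{pmatrix}\fh&0\\0&-\fh\end{pmatrix}+\hD,\qquad R_\Delta(z)=(z-H_\Delta)^{-1}.
\]
Let $G_z(x-y)$ be the kernel of $(z-\fh)^{-1}$, and put $D=-i\nabla$, $\omega_n=n+\frac12$ and $z_n=b+i\omega_n$.

We call $\Delta$ \emph{periodic} if it is bounded and periodic with respect to some lattice in $\R^2$. Integrals, norms and traces of periodic objects are taken per unit area. The BCS free energy for a contact interaction, measured from that of the normal state, is
\begin{equation}\label{eq:F}
\cF(\Delta)=\av{\Delta,W(D)\Delta}+\cN(\Delta)\in(-\infty,\infty],
\end{equation}
where
\begin{align}
W(p)&=\tau+\int_{\R^2}(1-\cos p\cdot x)\,\nu(x)\,dx,\qquad \nu(x)=\frac1k\sum_{n\in\Z}G_{z_n}(x)G_{-z_n}(x),\label{eq:W}\\
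\cN(\Delta)&=\frac1k\sum_{n\in\Z}\int_0^1t^3\,\Tr\big[\hD R_0\hD R_0\hD R_{t\Delta}\hD R_0\big](z_n)\,dt .\label{eq:N}
\end{align}
This is the standard model, with its ultraviolet divergence absorbed into $\tau$; see Appendix \ref{app}. No expansion in $\Delta$ has been made. Critical points solve the BdG equation
\begin{equation}\label{eq:BdG}
\boxed{W(D)\Delta+\cN'(\Delta)=0,}\qquad
\cN'(\Delta)(x)=\frac1k\sum_{n\in\Z}\big[R_0\hD R_0\hD R_\Delta\hD R_0\big]_{12}(z_n;x,x).
\end{equation}
The functional $\cF$ is invariant under the group $\cG$ generated by Euclidean motions, multiplication by constant phases and complex conjugation.

\subsection{The generalized Ginzburg--Landau functional}

Let
\[
\zeta_n=\omega_n-ib,\qquad S_m(b)=\sum_{n\ge0}\Re\zeta_n^{-m}.
\]
As $k\to\infty$, the gradient and the quartic coefficient of GL theory both become proportional to $S_3(b)$. This function has a unique zero $b_*\approx0.304$ in $(0,\frac12)$, and $S_5(b_*)<0$; see Lemma \ref{lem:w}. The \emph{tricritical point} is $(b,k,\tau)=(b_*,\infty,0)$. For $b$ slightly above $b_*$ the numbers
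\[
\Lambda=-S_5/16,\qquad a=-S_3/(8\Lambda)
\]
are positive. With $\rho=|\Delta|^2$ and $j=\Im\overline\Delta\nabla\Delta$, the place of the GL functional is then taken by the functional of Buzdin and Kachkachi \cite{BK},
\begin{equation}\label{eq:BK}
\boxed{\int\tau\rho+\Lambda\Big(\tfrac38|\nabla^2\Delta|^2-a|\nabla\Delta|^2+\tfrac54|\nabla\rho|^2+3|j|^2-2a\rho^2+2\rho^3\Big).}
\end{equation}
It guides our proof, but the theorems are about $\cF$ itself.

\subsection{Assumptions}

Let $\tau_c=\tau_c(b,k)$ be the value of $\tau$ for which $\min W=0$, and let $W_c$ be the corresponding symbol. Thus $\Delta=0$ is linearly unstable exactly when $\tau<\tau_c$. We assume
\begin{enumerate}
\item[(A1)] $b_*<b<b_1$,
\item[(A2)] $k\ge k_0(b)$,
\item[(A3)] $\tau=\tau_c-\eps$ with $0<\eps\le\eps_0(b)$.
\end{enumerate}
The theorems assert that $b_1>b_*$, $k_0(b)<\infty$ and $\eps_0(b)>0$ can be chosen so that their conclusions hold. We shall see that $W_c$ vanishes precisely on a circle $|p|=q$ with $q>0$, and that the quartic term $\cN_4$ of $\cN$ satisfies $\gamma:=\cN_4(\cos qx_1)>0$.

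\subsection{Main results}

The first theorem identifies the equilibrium states on both sides of the transition.

\begin{thm}\label{thm:main}
Assume {\rm(A1)} and {\rm(A2)}.
\begin{enumerate}
\item[(i)] If $\tau\ge\tau_c$, then $\cF(\Delta)>0$ for every periodic $\Delta\ne0$.
\item[(ii)] If {\rm(A3)} holds, there are $e_*<0$, $\kappa_*>0$ and an even, real analytic function $\Delta_*:\R\to\R$ with $\Delta_*(t+\pi/\kappa_*)=-\Delta_*(t)$ such that
\[
\cF(\Delta)\ge e_*\qquad\text{for every periodic }\Delta,
\]
with equality if and only if $\Delta$ has the form \eqref{eq:stripe}. These functions solve \eqref{eq:BdG}. Moreover, uniformly in $k$,
\begin{gather*}
\|\Delta_*-A_*\cos(\kappa_*\,\cdot)\|_{C^1}=O(\eps^{3/2}),\qquad A_*^2=\frac{\eps}{4\gamma}\big(1+O(\sqrt\eps)\big),\\
\kappa_*=q+O(\eps),\qquad e_*=-\frac{\eps^2}{16\gamma}\big(1+O(\eps)\big).
\end{gather*}
\end{enumerate}
\end{thm}

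The second theorem says that every deviation from stripes costs energy in proportion to the area it occupies. Let $\Sigma$ be the set of functions \eqref{eq:stripe} and
\[
\mathfrak d_y(\Delta)=\min\Big\{1,\ \inf_{\Delta'\in\Sigma}\int_{|x-y|<1}|\Delta-\Delta'|\,dx\Big\}.
\]

\begin{thm}\label{thm:stab}
Assume {\rm(A1)--(A3)}. There is $c>0$, depending only on $b$ and $\eps$, such that for every periodic $\Delta$, with any period lattice,
\begin{equation}\label{eq:stab}
\cF(\Delta)\ge e_*+c\int\mathfrak d_y(\Delta)^2\,dy .
\end{equation}
\end{thm}

\subsection{Discussion of the results}

(a) The profile $\Delta_*$ has exactly two zeros per period, and both are simple. Thus translation and rotation symmetry are broken, and the Larkin--Ovchinnikov state has strictly lower energy than constants, Fulde--Ferrell plane waves and all two-dimensional crystals. The transition is of second order. To our knowledge, this is the first proof that identifies a spatially modulated equilibrium state of the BCS model in more than one dimension.

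\smallskip
(b) The theorems are exact statements at fixed parameters, and the volume is not restricted in terms of $\eps$ or $k$. On a torus $\R^2/\ell\Z^2$ minimizers exist (Lemma \ref{lem:trunc}). Their energy tends to $e_*$ as $\ell\to\infty$, as one sees from the trial states of Section \ref{sec:profile} with $\kappa\in 2\pi\Z/\ell$. By \eqref{eq:stab} they are close to elements of $\Sigma$ outside a vanishing fraction of the torus.

\smallskip
(c) Non-periodic states do no better. For $\Delta\in L^\infty$ and $Q_\ell=[0,\ell]^2$, apply \eqref{eq:stab} to the extension of $1_{Q_\ell}\Delta$ with period $\ell+\sqrt\ell$. The copies decouple by Lemmas \ref{lem:loop} and \ref{lem:markov}, so
\[
\liminf_{\ell\to\infty}\ell^{-2}\cF(1_{Q_\ell}\Delta)\ge e_*+c\liminf_{\ell\to\infty}\ell^{-2}\int_{Q_\ell}\mathfrak d_y(\Delta)^2\,dy .
\]
If $\Delta$ is almost periodic, so is $\mathfrak d_y(\Delta)$. Energy density $e_*$ then forces $\Delta\in\Sigma$, which rules out quasicrystals.

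\smallskip
(d) The thresholds $b_1,k_0,\eps_0$ are not explicit. Some restriction is expected to be necessary, in view of the crystals predicted at low temperature \cite{Shi,MC}. In three dimensions the transition is predicted to be of first order \cite{BK,CM}, and our proof does not apply. All statements are made within BCS mean-field theory. Our model differs from that of \cite{FHO} by the Zeeman term and the zero range of the interaction.

\smallskip
(e) Exact stripes are known for certain sharp-interface and lattice models; see \cite{GM,GS,DR} and, for an isotropic energy, \cite{DR2}. The arguments there rest on interfacial energies and one-dimensional reflection positivity. We do not use either.

\subsection{Conventions}

We write $X\lesssim Y$ if $X\le CY$, where $C$ is independent of $b,k,\eps$ and the lattice. The symbols $\lesssim_b$ and $O_b$ allow dependence on $b$. Under (A1) and (A2), $o(1)$ is a quantity that becomes arbitrarily small when first $b_1-b_*$ is taken small and then $k_0(b)$ large. In particular, anything that tends to zero as $k\to\infty$ at fixed $b$ is $o(q^2)$.

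We also use \eqref{eq:F} for $\Delta\in L^2\cap L^\infty(\R^2)$, with ordinary integrals and traces. The estimates of Sections \ref{sec:prelim}--\ref{sec:nonlin} hold in both settings. We fix a smooth radial $\chi$ with $0\le\chi\le1$, $\chi=1$ for $|p|\le1$ and $\chi=0$ for $|p|\ge2$. Finally,
\[
\|f\|_{y,s}=\sup_x\,(1+|x-y|)^{-s}|f(x)| .
\]

\subsection{Outline of the proof}

The first task is to show that minimizers are uniformly small. In \cite{FHO} smallness is assumed, and the convexity that gives a priori bounds in \cite{FHSS} is not available near the tricritical point. We use instead that, as $k\to\infty$, the free energy becomes an average over lines of one-dimensional Dirac problems. This is the quasiclassical picture of \cite{Eil,KKSL}; the relation between the GL expansion and the conserved quantities of the nonlinear Schr\"odinger equation is familiar from \cite{BDT}. The trace formula of Zakharov and Shabat then represents the free energy as the integral of an explicit function against a \emph{positive} measure. At the tricritical point this lets us rescale large gap functions to small ones (Section \ref{sec:nonlin}). A maximum principle and a Liouville argument turn the resulting coercivity into a pointwise bound (Section \ref{sec:apriori}).

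Next we eliminate all momenta away from the circle $|p|=q$. This is a Lyapunov--Schmidt reduction in the spirit of \cite{FHO}, arranged to be exact and local. The leading part of the reduced energy is a sum of squares that vanishes only on cosine waves.

The remaining terms are small but extensive, and stripes can be bent at very little cost. We show in Section \ref{sec:rigid} that, once amplitude and wavelength are optimized, these terms are quadratic in the \emph{local} distance to the cosine waves. They are therefore absorbed by the squares, uniformly in the volume (Section \ref{sec:proof}).

\section{Preliminary material}\label{sec:prelim}

In this section $|\Re z|\le1$ and $\omega:=|\Im z|\ge\frac14$.

\subsection{The Green's function}

We have $G_z(x)=-\frac{ik}2H_0^{(1)}(\varkappa|x|)$, where $\varkappa^2=k^2+2kz$ and $\Im\varkappa>0$. Hankel's integral representation gives $|H_0^{(1)}(\zeta)|^2\le\frac{2}{\pi|\zeta|}e^{-2\Im\zeta}$ for $\Im\zeta>0$. Since $|\Re\varkappa|\Im\varkappa=k\omega$ and $k\lesssim|\varkappa|\lesssim k\sqrt\omega$, we obtain, for some $c>0$ and all $m\ge0$,
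\begin{equation}\label{eq:G}
\frac{|G_z(x)|^2}{k}\le\frac{k\,e^{-2|x|\Im\varkappa}}{2\pi|\varkappa||x|},\qquad
\frac1k\int|x|^me^{c|x|}|G_z(x)|^2dx\le C_m\,\omega^{-1-m/2}.
\end{equation}
For fixed $x\ne0$ and $\Im z>0$,
\begin{equation}\label{eq:Gas}
G_z(x)\sim -i\Big(\frac{k}{2\pi|x|}\Big)^{1/2}e^{i(k+z)|x|-i\pi/4}\qquad\text{as }k\to\infty .
\end{equation}

\subsection{Products of resolvents}

\begin{lemma}\label{lem:loop}
For each $M\ge1$ there are $c_0,C>0$ with the following property. Let $R_i=R_{\Delta_i}(z)$ with $\|\Delta_i\|_\infty\le M$, let $V_i$ be bounded matrix-valued functions, and let $\psi_i$ be real with $\sum_i(|\nabla\psi_i|+|\partial^2\psi_i|)\le c_0$. Then, for $m\ge1$,
\begin{equation}\label{eq:loop1}
\tfrac1k\big|(R_1V_1R_2\cdots V_mR_{m+1})(x,x)\big|\le C^m\omega^{-m}\prod_{i=1}^me^{\psi_i(x)}\|e^{-\psi_i}V_i\|_\infty .
\end{equation}
If $m\ge2$, $\sum\psi_i=0$ and $\sum1/p_i=1$, then
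\begin{equation}\label{eq:loop2}
\tfrac1k\big|\Tr V_1R_1\cdots V_mR_m\big|\le C^m\omega^{1-m}\prod_{i=1}^m\|e^{-\psi_i}V_i\|_{p_i},
\end{equation}
where in the periodic setting the $\psi_i$ are periodic. If all $\psi_i$ vanish and $\omega\ge M$, then $C$ is independent of $M$.
\end{lemma}

\begin{proof}
This is a Combes--Thomas argument. We have $R_\Delta=R_0(1+\hD R_\Delta)$ with $\|\hD R_\Delta\|\le M/\omega$, and
\[
e^{-\psi}\fh e^{\psi}-\fh=-\tfrac1{2k}\big(2\nabla\psi\cdot\nabla+\nabla^2\psi+|\nabla\psi|^2\big).
\]
Since $k^{-1}\|\nabla R_0\|\lesssim1$, a Neumann series shows that $R^\psi=e^{-\psi}R_\Delta e^{\psi}$ has the form $R_0B=B'R_0$ with $\|B\|,\|B'\|\le C$, if $c_0$ is small. By \eqref{eq:G},
\begin{equation}\label{eq:CT}
\|R^\psi\|\le C/\omega,\qquad\|R^\psi\delta_x\|_2^2+\|(R^\psi)^*\delta_x\|_2^2\le Ck/\omega .
\end{equation}
Conjugating $R_i$ with the weight $\psi_i+\dots+\psi_m$ gives \eqref{eq:loop1}. By cyclicity this proves \eqref{eq:loop2} when one $p_i$ equals $1$. Multilinear interpolation gives the remaining cases.
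\end{proof}

Thus \eqref{eq:N} converges. Its $n$-th summand is $-k^{-1}\log\det_4(1-R_0(z_n)\hD)$, averaged over Floquet fibers in the periodic case. Differentiating the regularized determinant gives
\[
d\cN(\Delta)w=2\Re\av{w,\cN'(\Delta)} .
\]
The resolvent identity gives $\cN=\cN_4+\cN_6+\dots$, where $\cN_m(\Delta)=\frac1{mk}\sum_n\Tr(R_0(z_n)\hD)^m$. For $\|\Delta\|_\infty\le M$, with constants depending on $M$, the lemma yields
\begin{equation}\label{eq:Nb}
\begin{gathered}
\|\cN'(\Delta)\|_\infty\lesssim\|\Delta\|_\infty^3,\qquad|d^2\cN(\Delta)[w,w]|\lesssim\|\Delta\|_\infty^2\|w\|_2^2,\\
|(\cN-\cN_4-\cN_6)(\Delta)|\lesssim\|\Delta\|_8^8 .
\end{gathered}
\end{equation}
In particular, $\cN$ is Lipschitz in the $L^1$ norm on bounded subsets of $L^\infty$.

\subsection{Symbols}\label{sec:symbols}

A translation invariant multilinear form is determined by its symbol, a function of the momenta of its arguments. We symmetrize symbols in the factors $\Delta$, and in the factors $\overline\Delta$. We say that a symbol $m$ has \emph{size $\beta$ at scale $\lambda$} if $\lambda^{|\alpha|}|\partial^\alpha m|\le\beta$ for $|\alpha|\le100$ and $|p_i|\le8\lambda$.

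Consider such a form of degree at most six, restricted to functions with Fourier support in $|p|\le4\lambda$. It is given by a kernel $K$ in the difference variables with $\int|K|(1+\lambda|x|)^{50}\lesssim\beta$. It therefore obeys H\"older's inequality with a constant $\lesssim\beta$.

\section{Linear analysis}\label{sec:lin}

\subsection{The tricritical point}

Define
\begin{equation}\label{eq:w}
w(E)=\sum_{n\ge0}\Re\frac{E^2}{\zeta_n(\zeta_n^2+E^2)}=S_3E^2-S_5E^4+O(E^6).
\end{equation}
By the asymptotics of the digamma function, $w(E)=\log|E|+O(1)$ at infinity.

\begin{lemma}\label{lem:w}
On $(0,\frac12)$ the function $S_3$ is strictly decreasing and has a zero $b_*$. At $b=b_*$ we have $S_5<0$, and $w(E)>0$ for all $E\neq0$.
\end{lemma}

\begin{proof}
Write $\zeta_n^{-3}=u_n+iv_n$. For $0<b<\frac12$ we have $-\arg\zeta_n\in(0,\frac\pi4)$. Hence $v_n>0$ and $S_3'=-3\sum\Im\zeta_n^{-4}<0$. Also $u_n>0$ for $n\ge1$. At $b=1/\sqrt{12}$ we have $u_0=0$, so $S_3>0$. At $b=\frac12$ we have $u_0=-2$ and $\sum_{n\ge1}u_n<1$. Thus $b_*\in(1/\sqrt{12},\frac12)$.

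At $b=b_*$ it follows that $\sum_{n\ge1}u_n=|u_0|\le v_0$. Write $\zeta_n^2+E^2=X_n-iB_n$. Then $B_n>0$, $B_0=b$, $X_0>0$ and $X_n\ge X_0+2$ for $n\ge1$. Since $S_3=0$,
\[
\frac{w(E)}{E^4}=\sum_{n\ge0}\frac{v_nB_n-u_nX_n}{X_n^2+B_n^2}
\ge\frac{|u_0|(X_0+b)}{X_0^2+b^2}-\frac{|u_0|}{X_0+2}>0 .
\]
The value at $E=0$ is $-S_5$.
\end{proof}

\subsection{The symbol $W$}

Let $\cA$ be the convolution algebra of measures with norm $\int(1+|x|)^{50}d|\mu|$. For $n\ge0$ and $N\ge1$ put
\[
\nu_n^\pm=\tfrac1{2k}|G_{b+i\omega_n}\pm G_{-b+i\omega_n}|^2,\qquad J_N=\sum_{n<N}\nu_n^+-\sum_{n\ge0}\nu_n^- .
\]
Then $\nu=\sum_{n\ge0}(\nu_n^+-\nu_n^-)$ and
\begin{equation}\label{eq:markov}
W(D)=\lambda_N+\cL_N-J_N*,\qquad \lambda_N=\tau+\int J_N,
\end{equation}
where $\cL_Nf(x)=\sum_{n\ge N}\int(f(x)-f(y))\nu_n^+(x-y)\,dy$. The operator $-\cL_N$ generates a Markov semigroup.

\begin{lemma}\label{lem:markov}
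We have $\lambda_N\ge\tau+\frac12\log N-C$ and $\sum_n\int|x|^me^{c|x|}(\nu_n^++\nu_n^-)\le C_m$ for $m\ge1$. The map $(b,k)\mapsto J_N\in\cA\cap L^1$ extends continuously to the compact set $[0,1]\times[4,\infty]$. So does $W-\tau$, in $C^\infty_{\rm loc}$, and at $k=\infty$
\begin{equation}\label{eq:Winf}
W(p)=\tau+\int_{\mathbb S^1}w(p\cdot e/2)\,\frac{de}{2\pi}=\tau+\tfrac18S_3|p|^2-\tfrac3{128}S_5|p|^4+O(|p|^6).
\end{equation}
Finally, $W(p)-\tau\to\infty$ as $|p|\to\infty$, uniformly in $b$ and $k$.
\end{lemma}

\begin{proof}
The moment bounds follow from \eqref{eq:G}. The resolvent identity and \eqref{eq:CT} give $\int e^{c|x|}\nu_n^-\lesssim\omega_n^{-3}$. Moreover,
\[
\frac1k\|G_{\pm b+i\omega}\|_2^2=\frac1{2\pi}\int_{-k/2}^\infty\frac{d\xi}{(\xi\mp b)^2+\omega^2}\ge\frac1{4\omega},
\]
so $\int(\nu_n^++\nu_n^-)\ge1/(2\omega_n)$. This bounds $\lambda_N$ from below. By \eqref{eq:Gas},
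\[
\nu_n^\pm\to\frac{e^{-2\omega_n|x|}}{2\pi|x|}\,(1\pm\cos2b|x|)\qquad\text{as }k\to\infty .
\]
Dominated convergence, based on \eqref{eq:G}, gives the continuity statements. Integration in polar coordinates gives \eqref{eq:Winf}. The last claim follows from $W\ge\lambda_N-|\widehat{J_N}|$ and the Riemann--Lebesgue lemma, which is uniform on compact subsets of $L^1$.
\end{proof}

We draw the consequences under (A1) and (A2). Write $W_c(p)=f(|p|^2)$ and fix a small $\lambda>0$. By \eqref{eq:Winf}, $f'(0)=-\Lambda a(1+o(1))$ and
\begin{equation}\label{eq:convex}
f''(|p|^2)=\tfrac34\Lambda+O(|p|^2)+o(1)\qquad\text{for }|p|\le2\lambda .
\end{equation}
At the tricritical point, $W(p)>0$ for $p\ne0$ by Lemma \ref{lem:w}. Hence $\tau_c=o(1)$, the symbol $W_c$ vanishes exactly on one circle $|p|=q$, and
\begin{equation}\label{eq:q}
q^2=\tfrac43a\,(1+o(1)),\qquad W_c(p)\ge c_\lambda>0\quad\text{for }|p|\ge\lambda/8 .
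\end{equation}

Let $\chi_0(p)=\chi\big(8(|p|-q)/q\big)$. It equals $1$ for $||p|-q|\le q/8$ and vanishes for $||p|-q|\ge q/4$.

\begin{lemma}\label{lem:cov}
The function $\cC=(1-\chi_0^2)/W_c\ge0$ is the Fourier transform of a measure with $\cA$-norm $\lesssim_b1$.
\end{lemma}

\begin{proof}
The operator $e^{-t\cL_N}$ is convolution with a probability measure. Its $\cA$-norm is at most $\exp\big(t\sum_n\int((1+|x|)^{50}-1)\nu_n^+\big)\le e^{Ct}$. Fix $N$ with $\lambda_N\ge C+1$ at $\tau=\tau_c$. Then $(\lambda_N+\cL_N)^{-1}$ has norm at most $1$.

By compactness there is $p_0\ge1$, independent of $b$ and $k$, such that $\tilde J=(1-\chi(D/p_0))J_N$ has norm at most $\frac12$. So $\lambda_N+\cL_N-\tilde J*$ has an inverse in $\cA$ of norm at most $2$. The symbol of this inverse equals $\cC$ for $|p|\ge2p_0$. The remaining part $\chi(p/2p_0)\,\cC(p)$ is smooth and compactly supported, with derivatives $\lesssim_b1$.
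\end{proof}

\section{Nonlinear analysis}\label{sec:nonlin}

\subsection{The semiclassical limit}

We recall the following facts about the Dirac operator $\left(\begin{smallmatrix}D&f\\ \overline f&-D\end{smallmatrix}\right)$ on the line, with $f\in C_c^\infty(\R)$; see \cite{ZS}, \cite[Part I, Ch.~I]{FT} and, for the determinant, \cite{KVZ}. The inverse transmission coefficient is
\[
\mathsf a_f(z)=\det\big(1-(z-D)^{-1}f(z+D)^{-1}\overline f\big),\qquad\Im z>0 .
\]
It has no zeros there and extends to $\R$, where $\log|\mathsf a_f|$ is \emph{nonnegative} and rapidly decaying. For $\Re\zeta>0$,
\begin{equation}\label{eq:ZS}
\log\mathsf a_f(i\zeta)=\frac1\pi\int_\R\frac{\log|\mathsf a_f(E)|}{\zeta+iE}\,dE,\qquad\|f\|_2^2=\frac2\pi\int_\R\log|\mathsf a_f(E)|\,dE .
\end{equation}
Reflecting $f$ replaces $|\mathsf a_f(E)|$ by $|\mathsf a_f(-E)|$. As $\zeta\to\infty$, the part of $\log\mathsf a_f(i\zeta)$ that is even under this reflection has the expansion
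\begin{equation}\label{eq:hier}
\frac1{2\zeta}\int\rho-\frac1{(2\zeta)^3}\int\big(|f'|^2+\rho^2\big)+\frac1{(2\zeta)^5}\int\big(|f''|^2+\tfrac52\rho'^2+6j^2+2\rho^3\big)+\dots,
\end{equation}
where $\rho=|f|^2$ and $j=\Im\overline ff'$. (It follows from $\log\mathsf a_f(i\zeta)=\int\overline fr$, where $r'=-2\zeta r+f-\overline fr^2$ and $r(-\infty)=0$.)

Parametrize oriented lines in the plane by their direction $e$ and offset $y\in\R$, with measure $d\mathfrak l=\frac{de}{2\pi}dy$. For $\Delta\in C_c^\infty(\R^2)$ let $\Delta_{\mathfrak l}$ be the restriction to the line $\mathfrak l$, and set
\[
d\mu_\Delta(E)=\frac2\pi\Big(\int\log|\mathsf a_{\Delta_{\mathfrak l}}(E)|\,d\mathfrak l\Big)dE .
\]
This is a positive, even measure of mass $\|\Delta\|_2^2$.

\begin{lemma}\label{lem:semi}
As $k\to\infty$, the symbols of the $\cN_m$ converge in $C^\infty_{\rm loc}$, uniformly in $b$. For $b$ near $b_*$, the limits of $\cN_4$ and $\cN_6$ agree with the quartic and sextic parts of \eqref{eq:BK}, up to symbols that are $O(|p|^4)$ and $O(|p|^2)$, respectively. For $\Delta\in C_c^\infty(\R^2)$, locally uniformly in $(b,\tau)$,
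\begin{equation}\label{eq:Finf}
\cF(\Delta)\to\cF_\infty(\Delta):=\int_\R\big(\tau+w(E)\big)\,d\mu_\Delta(E).
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi(p)=(p^2-k^2)/2k$ and let $m\ge4$ be even. The symbol of $k^{-1}\Tr(R_0(z)\hD)^m$ is a sum of two terms of the form
\[
\frac1k\int\prod_{i=1}^m\big(z\pm(-1)^i\xi(p+s_i)\big)^{-1}\frac{dp}{(2\pi)^2},
\]
where the $s_i$ are partial sums of the momenta. By H\"older's inequality this is at most $C^m\omega^{1-m}$.

In the variables $\xi=\xi(p)$ and $e=p/|p|$ we have $dp=k\,d\xi\,de$ and
\[
\xi(p+s)=\xi+(1+2\xi/k)^{1/2}\,e\cdot s+s^2/2k\longrightarrow\xi+e\cdot s .
\]
For bounded $s$ and large $k$, each factor is $O((|\xi|+\omega)^{-1})$, and so are its $s$-derivatives. Dominated convergence gives convergence of the symbols in $C^\infty_{\rm loc}$. The limit is the symbol of the corresponding trace for the Dirac operator with potential $\Delta_{\mathfrak l}$, integrated against $d\mathfrak l$.

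Summing the series in $m$ we find, for large $\Im z$,
\[
\tfrac1k\log{\det}_4\big(1-R_0(z)\hD\big)\to\int\big(\log\mathsf a_{\Delta_{\mathfrak l}}(z)-\text{its term quadratic in }\Delta_{\mathfrak l}\big)\,d\mathfrak l .
\]
Both sides are analytic in $z$, and the left side is $O(\omega^{-3})$ by \eqref{eq:loop2}. By Vitali's theorem the convergence holds locally uniformly for $|\Re z|\le1$, $\Im z>\frac14$. (At $|\Re z|=1$ we use that the bounds persist in a slightly wider strip.) We may then sum over $z_n=i\zeta_n$; the terms with $n<0$ are the complex conjugates.

The quadratic term of $\log\mathsf a_f(i\zeta)$ is $\int|\hat f(p)|^2(2\zeta+ip)^{-1}dp/2\pi$, which matches \eqref{eq:Winf}. Therefore
\[
\cF(\Delta)\to\tau\|\Delta\|_2^2+\sum_{n\ge0}2\Re\int\Big(\frac{\|\Delta_{\mathfrak l}\|_2^2}{2\zeta_n}-\log\mathsf a_{\Delta_{\mathfrak l}}(i\zeta_n)\Big)d\mathfrak l .
\]
Inserting \eqref{eq:ZS} and using that $\mu_\Delta$ is even gives \eqref{eq:Finf}.

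By scaling, the term of $\log\mathsf a_f(i\zeta)$ of degree $m$ with $l$ derivatives is proportional to $\zeta^{1-m-l}$. So the Taylor coefficients of the limiting symbols can be read off from \eqref{eq:hier}. Averaging over directions, with $\int e_1^2\frac{de}{2\pi}=\frac12$, gives the coefficients in \eqref{eq:BK}.
\end{proof}

Put
\[
Q_q(u)=\int\tfrac54|\nabla\rho|^2+3|j|^2-\tfrac32q^2\rho^2,\qquad\rho=|u|^2,\quad j=\Im\overline u\nabla u .
\]
The symbol of $\cN_4$ is even. By the lemma, \eqref{eq:q} and Taylor's formula, the symbol of $\cN_4-\Lambda Q_q$ is therefore
\begin{equation}\label{eq:sym4}
o(q^2)+\sum_{|\alpha|=2}p^\alpha m_\alpha(p),
\end{equation}
where the first term is a constant and the $m_\alpha$ have size $O(\lambda^2)+o(1)$ at scale $\lambda$, for $q\le\lambda\le1$. In particular, \eqref{eq:sym4} has size $o(q^2)$ at scale $q$. Likewise, the symbol of $\cN_6-2\Lambda\|\cdot\|_6^6$ has size $O(\lambda)+o(1)$ at scale $\lambda$.

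\subsection{Small gap functions}

\begin{prop}\label{prop:small}
There are absolute constants $\delta_0,c>0$ such that, under {\rm(A1)} and {\rm(A2)},
\[
\av{\Delta,W_c\Delta}+\cN(\Delta)\ge c\|\Delta\|_6^6\qquad\text{whenever }\|\Delta\|_\infty\le\delta_0 .
\]
\end{prop}

\begin{proof}
Let $T=\av{\Delta,W_c\Delta}$, $u=\chi(D/\lambda)\Delta$ and $r=\Delta-u$, where $\lambda$ will be chosen small. Split $u=u'+u''$ with $u'=\chi(8D/\lambda)u$. By \eqref{eq:q}, $\|r\|_2^2+\|u''\|_2^2\le C_\lambda T$.

Expand $\cN_4(u'+u''+r)-\cN_4(u)$. The terms with one factor $r$ and three factors $u'$ vanish by momentum conservation. Every other term has two factors among $r$ and $u''$. Using \eqref{eq:loop2}, \eqref{eq:Nb} and $\|r\|_6^3\lesssim\delta_0^2\|r\|_2$, we get
\begin{equation}\label{eq:s1}
|\cN(\Delta)-\cN_4(u)-\cN_6(u)|\le C_\lambda\delta_0^2\big(T+\|u\|_6^6\big).
\end{equation}

Let $L_q=\nabla^2+q^2$ and $X=\|L_qu\|_2^2+q^2\|u\|_4^4+\|u\|_6^6$. We claim that
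\begin{equation}\label{eq:s2}
|\cN_4(u)-\Lambda Q_q(u)|+|\cN_6(u)-2\Lambda\|u\|_6^6|\le(O(\lambda)+o(1))X .
\end{equation}
To see this, split $u=u_1+u_2$ with $u_1=\chi(D/2q)u$. Bernstein's inequality gives $\|\partial^lu_1\|_4\lesssim q^l\|u\|_4$. Also $\|\partial^2u_2\|_2\lesssim\|L_qu\|_2$, and the Gagliardo--Nirenberg inequality gives $\|\nabla u_2\|_3^2\lesssim\|L_qu\|_2\|u\|_6$. By H\"older's inequality, each term $p^\alpha m_\alpha$ in \eqref{eq:sym4} contributes at most the size of $m_\alpha$ times
\[
\|\partial^2u_2\|_2\|u\|_6^3+\big(\|\nabla u_2\|_3\|u\|_6+q\|u\|_4^2\big)^2\lesssim X .
\]
This proves \eqref{eq:s2}.

Integration by parts gives $\Re\int\rho\,\overline uL_qu=\int q^2\rho^2-\frac34|\nabla\rho|^2-|j|^2$. Hence
\begin{equation}\label{eq:s3}
\tfrac38\|L_qu\|_2^2+Q_q(u)+2\|u\|_6^6=\int\tfrac38\big|L_qu-\tfrac{20}9\rho u\big|^2+\tfrac4{27}\rho^3+\tfrac16q^2\rho^2+\tfrac43|j|^2\gtrsim X .
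\end{equation}
By \eqref{eq:convex}, $T\ge\av{u,W_cu}\ge(\frac38\Lambda-O(\lambda^2)-o(1))\|L_qu\|_2^2$. Thus for small fixed $\lambda$ and $\theta$ we have $(1-\theta)T+\cN_4(u)+\cN_6(u)\gtrsim X$. For small $\delta_0$, the error \eqref{eq:s1} is absorbed by $\theta T$ and $X$. Since $\|\Delta\|_6^6\lesssim X+T$, the proposition follows.
\end{proof}

\subsection{Large gap functions}

\begin{prop}\label{prop:large}
For each $M\ge1$ there is $c>0$ with the following property. Let $(b_i,k_i,\tau_i)\to(b_*,\infty,0)$, and let $f_i$ be supported in a fixed ball with $\|f_i\|_\infty\le M$. Then the corresponding functionals satisfy
\[
\liminf_{i\to\infty}\big(\cF_i(f_i)-c\|f_i\|_6^6\big)\ge0 .
\]
\end{prop}

\begin{proof}
Let $\cF_\infty$ be the limit \eqref{eq:Finf} at the tricritical point. Let $\Delta\in C_c^\infty$ with $\|\Delta\|_\infty\le M$. Put $s=M/\delta_0$ and $\Delta_s=s^{-1}\Delta(\cdot/s)$. Then $\mu_{\Delta_s}$ is the image of $\mu_\Delta$ under $E\mapsto E/s$.

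By Lemma \ref{lem:w} and the behavior of $w$ at zero and at infinity, $w(E/s)\le C_sw(E)$. \emph{Because $\mu_\Delta$ is positive}, this implies $\cF_\infty(\Delta_s)\le C_s\cF_\infty(\Delta)$. Now apply Proposition \ref{prop:small} to $\Delta_s$, along parameters that satisfy (A1), (A2) and tend to the tricritical point. This gives $\cF_\infty(\Delta_s)\gtrsim\|\Delta_s\|_6^6=s^{-4}\|\Delta\|_6^6$. Hence
\[
\cF_\infty(\Delta)\ge c\|\Delta\|_6^6 .
\]

We may assume that $\cF_i(f_i)$ is bounded. As $W_i(p)\to\infty$ for $|p|\to\infty$ uniformly in $i$, a subsequence of the $f_i$ converges in $L^2$ to some $f$. Let $\Delta$ be the convolution of $f$ with a smooth, compactly supported probability density. Since $W_\infty\ge0$, Fatou's lemma gives
\[
\liminf\av{f_i,W_if_i}\ge\av{f,W_\infty f}\ge\av{\Delta,W_\infty\Delta} .
\]
By \eqref{eq:Nb} and Lemma \ref{lem:semi}, $\liminf\cF_i(f_i)\ge\cF_\infty(\Delta)-C\|f-\Delta\|_1$. It remains to let $\Delta\to f$.
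\end{proof}

\section{A priori bounds}\label{sec:apriori}

In this section $|\tau|\le1$. Fix a lattice and $0<\eta\le1$. Following Ekeland \cite{Ek}, we call a periodic $\Delta$ an \emph{$\eta$-minimizer} if
\[
\cF(\Delta)\le\cF(\Delta')+\eta\|\Delta-\Delta'\|_1
\]
for all periodic $\Delta'$ with this lattice.

\subsection{A maximum principle}

\begin{lemma}\label{lem:trunc}
There are absolute constants $M_0$ and $N_0$ such that every $\eta$-minimizer satisfies
\begin{equation}\label{eq:max}
\|\Delta\|_\infty\le M_0,\qquad\|\Delta\|_\infty\lesssim\eta+\big\||J_{N_0}|*|\Delta|\big\|_\infty .
\end{equation}
For every periodic $\Delta$ there is an $\eta$-minimizer $\Delta_1$ with
\begin{equation}\label{eq:ek}
\cF(\Delta_1)+\eta\|\Delta-\Delta_1\|_1\le\cF(\Delta).
\end{equation}
Moreover, $\cF$ attains its minimum for each lattice.
\end{lemma}

\begin{proof}
Let $M=\|\Delta\|_\infty>0$ and $\Delta^\flat=\Delta\min\{1,M/(2|\Delta|)\}$. The truncation is a contraction of $\C$, so it decreases the form of $\cL_N$. Also $|\Delta|^2-|\Delta^\flat|^2\ge M|\Delta-\Delta^\flat|$. If $\lambda_N>0$, it follows from \eqref{eq:markov} that
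\begin{equation}\label{eq:tr}
\cF(\Delta)-\cF(\Delta^\flat)\ge\Big(\lambda_NM-2\sup_{|f|\le|\Delta|}\|\cN'(f)-J_N*f\|_\infty\Big)\|\Delta-\Delta^\flat\|_1 .
\end{equation}

Let $M\ge1$ and $N=\lceil M\rceil$. We claim that the supremum is $\lesssim M$. In $\cN'(f)-J_N*f$, the terms with $|\omega_n|>N$ contribute $\lesssim\sum_{n\ge N}(M^3+M)\omega_n^{-3}\lesssim M$. The others add up to $k^{-1}\sum_{|\omega_n|<N}R_f(z_n)_{12}(x,x)$. Write
\[
\sum_{|\omega_n|<N}R_f(z_n)=N\big(R_f(b+iN)+R_f(b-iN)\big)+\Psi(H_f-b),
\]
where
\[
\Psi(E)=\frac{2NE}{E^2+N^2}-\sum_{n=0}^{N-1}\frac{2E}{E^2+\omega_n^2}.
\]
We have $|\Psi|\le1+\pi$ everywhere and $|\Psi(E)|\le2N^2/E^2$ for $|E|\ge N$. Hence $|\Psi(E)|\lesssim N^2/(E^2+N^2)$, and \eqref{eq:CT} gives $|\Psi(H_f-b)(x,x)|\lesssim kN$. Since $(R_f)_{12}=(R_0\widehat fR_f)_{12}$, \eqref{eq:loop1} gives $|R_f(b\pm iN)_{12}(x,x)|\lesssim kM/N$. This proves the claim.

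As $\lambda_N\ge\frac12\log M-C$, the bracket in \eqref{eq:tr} exceeds $2$ when $M\ge M_0$. This proves the first bound in \eqref{eq:max}. By repeated truncation, the minimization of $\cF(\cdot)+\eta\|\cdot-\Delta\|_1$, or of $\cF$, can be restricted to $\|\cdot\|_\infty\le M_0$. There the minimum is attained, because $W\to\infty$ and $\cN$ is continuous in $L^2$. The minimizer $\Delta_1$ satisfies \eqref{eq:ek}, and it is an $\eta$-minimizer by the triangle inequality.

Finally, if $M\le M_0$, then $\|\cN'(f)\|_\infty\le CM$ by \eqref{eq:Nb}. For an $\eta$-minimizer the bracket in \eqref{eq:tr} is at most $\eta$. Choosing $N_0$ with $\lambda_{N_0}\ge2C+1$ gives the second bound in \eqref{eq:max}.
\end{proof}

\subsection{A Liouville argument}

\begin{prop}\label{prop:liou}
Consider a sequence of parameters, and of lattices whose shortest vectors tend to infinity. Let $\Delta_i$ be $\eta_i$-minimizers with $\eta_i\to0$. Suppose there is $c>0$ such that
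\[
\liminf\big(\cF_i(f_i)-c\|f_i\|_6^6\big)\ge0
\]
whenever the $f_i$ are supported in a fixed ball of $\R^2$ and $\|f_i\|_\infty\le\|\Delta_i\|_\infty$. Then $\|\Delta_i\|_\infty\to0$.
\end{prop}

\begin{proof}
The kernels $J_{N_0}$ lie in a compact subset of $L^1$. By \eqref{eq:max} and translation invariance it thus suffices to show that $\int_{B_1}|\Delta_i|^6\to0$. In this proof, integrals and energies are taken over the Voronoi cell of the origin and are not normalized.

\emph{Step 1: localization.} Let $1\le s\le r$, and let $\Omega$ be the annulus $r\le|x|\le r+s$. Choose $\varphi,\tilde\varphi\ge0$ with $\varphi^2+\tilde\varphi^2=1$ and gradients $\lesssim1/s$, such that $\varphi=1$ on $B_r$ and $\varphi=0$ outside $B_{r+s}$. Extend them periodically. We claim that for $\|\Delta\|_\infty\le M_0$
\begin{equation}\label{eq:ims}
\cF(\varphi\Delta)+\cF(\tilde\varphi\Delta)-\cF(\Delta)\lesssim\int e^{-c\dist(x,\Omega)}\big(s^{-2}|\Delta|^2+|\Delta|^4\big)\,dx .
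\end{equation}
The quadratic parts contribute
\[
\tfrac12\iint\nu(x-y)\big[(\varphi(x)-\varphi(y))^2+(\tilde\varphi(x)-\tilde\varphi(y))^2\big]\Re\overline{\Delta(x)}\Delta(y) .
\]
The bracket is $\lesssim|x-y|^2/s^2$, and it vanishes unless the segment from $x$ to $y$ meets $\Omega$ or one of its periodic copies. So Lemma \ref{lem:markov} gives the desired bound.

For $\cN$, write $\Delta=\Delta_{\rm in}+1_\Omega\Delta+\Delta_{\rm out}$. Let $\psi$ be a smoothed version of $c\dist(\cdot,\Omega)$, with $c$ small. Removing the part on $\Omega$ from $\Delta$, $\varphi\Delta$ or $\tilde\varphi\Delta$ changes $\cN$ by an integral of $d\cN$. This is a trace with one factor supported in $\Omega$ and three factors bounded by $|\Delta|$. By \eqref{eq:loop2} it is $\lesssim\|e^{3\psi}1_\Omega\Delta\|_4\|e^{-\psi}\Delta\|_4^3\lesssim\|e^{-\psi}\Delta\|_4^4$.

Next, $\cN(\Delta_{\rm in}+\Delta_{\rm out})-\cN(\Delta_{\rm in})-\cN(\Delta_{\rm out})$ is an integral of $d^2\cN[\Delta_{\rm in},\Delta_{\rm out}]$. The traces that occur contain $\Delta_{\rm in}$, $\Delta_{\rm out}$ and at least two more factors bounded by $|\Delta|$. Let $\tilde\psi$ be the signed version of $\psi$, positive inside the annulus. Apply \eqref{eq:loop2} with the weights $e^{\psi-2\tilde\psi}$, $e^{\psi+2\tilde\psi}$, $e^{-\psi}$, $e^{-\psi}$ on these four factors. We again obtain $\lesssim\|e^{-\psi}\Delta\|_4^4$. This proves \eqref{eq:ims}.

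\emph{Step 2: a growth inequality.} For fixed $r$ we have $\cF_i(\Delta_i)\le\cF_i(\tilde\varphi\Delta_i)+C\eta_ir^2$. By the exponential decay in Lemmas \ref{lem:loop} and \ref{lem:markov}, the energy of $\varphi\Delta_i$ on the torus and the energy of one copy of it on the plane differ by a quantity tending to zero. The hypothesis and \eqref{eq:ims} therefore give
\[
\int_{B_r}|\Delta_i|^6\le C\int e^{-c\dist(x,\Omega)}\big(s^{-2}|\Delta_i|^2+|\Delta_i|^4\big)dx+\epsilon_i,
\]
where $\epsilon_i\to0$ uniformly for bounded $r$.

Pass to a subsequence such that $m(\ell)=\lim\int_{B_\ell}|\Delta_i|^6$ exists for all dyadic $\ell$. For $\ell\ge1$ take $s=\ell^{1/3}$ and average over $r\in[\ell,2\ell]$. The averaged weight is $\lesssim s/\ell$, and it is exponentially small unless $\ell/2\le|x|\le4\ell$. With $X_\ell=m(4\ell)-m(\ell/2)$, H\"older's inequality gives
\begin{equation}\label{eq:growth}
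m(\ell)\lesssim\frac s\ell\Big(s^{-2}\ell^{4/3}X_\ell^{1/3}+\ell^{2/3}X_\ell^{2/3}\Big)+e^{-c\ell}=X_\ell^{1/3}+X_\ell^{2/3}+e^{-c\ell}.
\end{equation}
In particular, $1+m(\ell)\le C(1+m(4\ell))^{2/3}$. Iterating this and using $m(\ell)\lesssim\ell^2$ shows that $m$ is bounded. Hence $X_\ell\to0$. Since $m$ is nondecreasing, \eqref{eq:growth} now gives $m\equiv0$.
\end{proof}

\begin{cor}\label{cor:small}
Assume {\rm(A1)} and {\rm(A2)}. For each $\delta>0$ there are $\eps_1,\eta,\ell_0>0$, independent of $b$ and $k$, with the following property. If $0\le\tau_c-\tau\le\eps_1$ and the shortest lattice vector has length at least $\ell_0$, then every $\eta$-minimizer satisfies $\|\Delta\|_\infty\le\delta$.
\end{cor}

\begin{proof}
We apply Proposition \ref{prop:liou} twice. First, Proposition \ref{prop:large} with $M=M_0$ verifies its hypothesis along any sequence tending to the tricritical point. So the assertion holds for $\delta=\delta_0$, if $b_1-b_*$ is small and $k_0$ is large.

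Now take any sequence satisfying (A1) and (A2), along which $0\le\tau_c-\tau\to0$, $\eta\to0$ and the shortest lattice vector tends to infinity. Eventually $\|\Delta_i\|_\infty\le\delta_0$, so Proposition \ref{prop:small} verifies the hypothesis. Hence $\|\Delta_i\|_\infty\to0$.
\end{proof}

\section{Rigidity of stripes}\label{sec:rigid}

This section is independent of the BCS model. Let $\cB$ be the set of periodic functions, with any lattice, whose Fourier support lies in $\frac12\le|p|\le\frac32$. Fix a smooth radial $\chi_1$ that equals $1$ on this annulus and is supported in $\frac14\le|p|\le\frac74$. Let
\[
\cM=\{e^{i\vartheta}\cos(e\cdot x-s)\},\qquad L=\nabla^2+1,\qquad P=|v|^2+|\nabla v|^2,\qquad j=\Im\overline v\nabla v .
\]
Elements of $\cM$ satisfy $Lv=0$, $P=1$ and $j=0$. We measure the local distance to $\cM$ by
\[
d_y=\min_{\sigma\in\cM}\|v-\sigma\|_{y,4},\qquad\cD(v)=\int(d_y^2+d_y^4)\,dy .
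\]
The set $\cM$ is the quotient of a three-dimensional torus by a finite group acting freely. It is a compact $C^2$ submanifold for the norm $\|\cdot\|_{y,4}$, and it is embedded by restriction to any ball. In particular,
\begin{equation}\label{eq:lingrowth}
|\sigma(x)-\sigma'(x)|\lesssim(1+|x-y|)\,\|\sigma-\sigma'\|_{L^\infty(B_{1/2}(y))}\qquad(\sigma,\sigma'\in\cM).
\end{equation}
At $\cos x_1$ its tangent space is spanned by $i\cos x_1$, $\sin x_1$ and $x_2\sin x_1$.

\subsection{A sum of squares}

We call a functional \emph{of type $L$} if it is $\cG$-invariant and equals $\Re\av{Lv,Z(v)}$ on $\cB$, where $Z$ is a sum of a linear and a cubic translation invariant map with smooth symbols.

\begin{lemma}\label{lem:sos}
The functional $4Q_1(v)-\|v\|_2^2+\frac14-\cS(v)$ is of type $L$, where
\[
\cS(v)=\tfrac14\int(P-1)^2+\tfrac12|\nabla P|^2+\tfrac12|\nabla^2j|^2-|\nabla j|^2+20|j|^2\ \ge\ \tfrac14\int(P-1)^2+|j|^2 .
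\]
\end{lemma}

\begin{proof}
Let the two factors $v$ carry momenta $p_1,p_2$, and the two conjugated factors $p_3,p_4$, with $p_1+p_2=p_3+p_4$. Let $s,t,r$ be the squared lengths of $p_1+p_2$, $p_1-p_3$ and $p_1-p_4$. Write $\equiv$ for equality of polynomials modulo the ideal generated by the $|p_i|^2-1$. We have $s+t+r=\sum|p_i|^2\equiv4$.

The mutual scalar products of the three vectors above are linear combinations of the differences $|p_i|^2-|p_l|^2$. The Gram determinant of three vectors in the plane vanishes, so $str\equiv0$.

The forms $\int\rho^2$, $\int|\nabla\rho|^2$, $\int|j|^2$ and $\int P^2$ have unsymmetrized symbols $1$, $t$, $\frac14(s-r)$ and $\equiv\frac14(4-t)^2$. Each additional pair of derivatives on $j$ or $P$ multiplies the symbol by $t$. Symmetrization exchanges $t$ and $r$. Thus $\int|j|^2$ has symbol $\equiv\frac18(3s-4)$, and $16Q_1$ has symbol $\equiv8s-8$.

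The form $\int P^2+\frac12|\nabla P|^2+\frac12|\nabla^2j|^2-|\nabla j|^2$ has unsymmetrized symbol
\[
\equiv\tfrac18\big[(4-t)^2(2+t)+(s-r)(t^2-2t)\big]\equiv\tfrac18\big[32-8t+4tr-2t^2r\big].
\]
This symmetrizes to $\equiv2+\frac s2+\frac18str\equiv2+\frac s2$. Adding the symbol of $20\int|j|^2$ gives $8s-8$. So the quartic parts agree up to terms containing a factor $Lv$ or $\overline{Lv}$.

For the quadratic parts use $\int P=2\|v\|_2^2-\av{v,Lv}$. The lower bound on $\cS$ follows from $\frac12t^2-t+20\ge1$.
\end{proof}

\begin{lemma}\label{lem:rigid}
For $v\in\cB$ we have $\cD(v)\lesssim\int|Lv|^2+(P-1)^2+|j|^2$.
\end{lemma}

\begin{proof}
\emph{Step 1: exact solutions.} Suppose that $Lv=0$, $P=1$ and $j=0$ on a ball. Then $v$ is analytic there, and $j=0$ makes it real up to a constant phase. On some disc $|v|<1$, so $v=\cos\Theta$ with $|\nabla\Theta|=1$ and $\nabla^2\Theta=0$. Then $0=\nabla^2|\nabla\Theta|^2=2|\partial^2\Theta|^2$, so $\Theta$ is affine. Hence $v$ agrees on the ball with an element of $\cM$.

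Now let $w_1+iw_2$ solve the linearization of the three equations at $\cos x_1$ on a ball. The equation for $j$ gives $w_2\in\R\cos x_1$. The equation for $P$ reads $w_1\cos x_1=\partial_1w_1\sin x_1$, so locally $w_1=f(x_2)\sin x_1$. Then $Lw_1=0$ gives $f''=0$. By analyticity, the solution is a tangent vector to $\cM$.

\emph{Step 2: a local estimate.} Let
\[
\delta_y=\min_{\sigma\in\cM}\|v-\sigma\|_{L^\infty(B_1(y))},\qquad Y_y^2=\int_{B_1(y)}|Lv|^2+(P-1)^2+|j|^2 .
\]
We claim that $\delta_y\le\theta d_y+C_\theta Y_y$ for every $\theta>0$. Otherwise there are $v_i\in\cB$ with $\delta^{(i)}>\theta d^{(i)}+iY^{(i)}$ at $y=0$. As $\delta_y\lesssim d_y$, we have $Y^{(i)}/d^{(i)}\to0$. Since $v=\chi_1(D)v$, a sequence in $\cB$ that is bounded in $\|\cdot\|_{0,4}$ is precompact in $C^\infty_{\rm loc}$. The same holds for differences with elements of $\cM$. Along a subsequence one of three cases occurs.
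\begin{itemize}
\item If $d^{(i)}\to\infty$, then $v_i/d^{(i)}$ has a limit that is nonzero on $B_1$. Hence $Y^{(i)}\ge c\,(d^{(i)})^2$, a contradiction.
\item If $d^{(i)}$ has a finite positive limit, then $v_i$ converges to an exact solution on $B_1$. By Step 1, $\delta^{(i)}\to0$, a contradiction.
\item If $d^{(i)}\to0$, let $\sigma_i$ attain $d^{(i)}$. Then $(v_i-\sigma_i)/d^{(i)}$ converges to a solution of the linearized system on $B_1$, hence to a tangent vector. Moving $\sigma_i$ along $\cM$ in this direction gives $\delta^{(i)}/d^{(i)}\to0$, a contradiction.
\end{itemize}

\emph{Step 3: summation.} Join $y$ to $x$ by a chain of neighboring points $y+n$, where $n\in\frac12\Z^2$ and $|n|\lesssim1+|x-y|$. Apply \eqref{eq:lingrowth} to the optimal elements of $\cM$ for consecutive unit balls. This gives
\[
d_y\lesssim\sum_{n\in\frac12\Z^2}(1+|n|)^{-3}\delta_{y+n}.
\]
Thus $\|d\|_2\lesssim\|\delta\|_2\le\theta\|d\|_2+C_\theta\|Y\|_2$, and a small $\theta$ yields $\|d\|_2\lesssim\|Y\|_2$.

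Finally, $v=\chi_1(D)v$ and $|v|^4\le2+2(P-1)^2$ give $d_y^4\lesssim1+\int_{\R^2}(1+|x-y|)^{-16}(P-1)^2dx$. Distinguishing bounded and large $d_y$, we may replace the summand $1$ by $d_y^2$. Averaging over $y$ completes the proof.
\end{proof}

\subsection{Perturbations}

\begin{lemma}\label{lem:typeL}
If $\Phi$ is of type $L$, there is $\alpha\in\R$ such that for $v\in\cB$
\[
|\Phi(v)-\alpha\av{v,Lv}|\le C\,(1+\|v\|_\infty)\,\|Lv\|_2\,\cD(v)^{1/2}.
\]
Here $C$ depends only on finitely many derivatives of the symbols of $Z$.
\end{lemma}

\begin{proof}
By averaging we may assume that $Z$ commutes with $\cG$. We may also replace $Z$ by $\chi_1(D)Z$. Then $Z(\cos x_1)$ is a real, even, $2\pi$-periodic function of $x_1$ whose only frequencies are $\pm1$. So $Z(\sigma)=\alpha\sigma$ for all $\sigma\in\cM$. Comparing $v$ with the element of $\cM$ that attains $d_y$, we find
\[
|Z(v)(y)-\alpha v(y)|\le Cd_y(1+\|v\|_{y,4}^2)\le C(1+\|v\|_\infty)(d_y+d_y^2).
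\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

Let $M\ge2$. Consider the convex set of functions with Fourier support in $|p|\le2$ and $\|v\|_\infty\le M$. We call a $\cG$-invariant functional $\Phi$ \emph{local with constant $\beta$} if, for periodic $v$ in this set,
\[
\Phi(v)=\int\phi_x(v)\,dx,\qquad\phi_x(v)=\phi(v(\cdot+x)),
\]
where $\phi$ is a real $C^2$ function on the set satisfying
\begin{equation}\label{eq:local}
|d^i\phi(v)[w_1,\dots,w_i]|\le\beta\,(1+\|v\|_{0,12})^{4-i}\prod_{l=1}^i\|w_l\|_{0,12},\qquad i=0,1,2 .
\end{equation}
The next lemma is the key to uniformity in the volume.

\begin{lemma}\label{lem:calib}
If $\Phi$ is local with constant $\beta$, there are $\alpha,\alpha'\in\R$ such that for $v\in\cB$ with $\|v\|_\infty\le M$
\[
\Big|\Phi(v)-\Phi(\cos x_1)-\alpha\av{v,Lv}-\alpha'\big(\|v\|_2^2-\tfrac12\big)\Big|\lesssim\beta\,\cD(v).
\]
The implicit constant is independent of $M$ and of the lattice.
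\end{lemma}

\begin{proof}
\emph{Step 1: normalization.} By averaging we may assume that $\phi$ is invariant under $O(2)$, phases and conjugation. For $v=A\cos\kappa x_1$ we have $\av{v,Lv}=\frac12A^2(1-\kappa^2)$ and $\|v\|_2^2=\frac12A^2$. These two functions have independent differentials at $(A,\kappa)=(1,1)$. After subtracting multiples of size $O(\beta)$ of them, we may assume that $g(A,\kappa)=\Phi(A\cos\kappa x_1)$ is stationary at $(1,1)$. We must then show that $|\Phi(v)-g(1,1)|\lesssim\beta\cD(v)$.

For $\sigma\in\cM$ define $K_\sigma$ by $d\phi_x(\sigma)\chi_1(D)w=\Re\int_{\R^2}\overline{K_\sigma(x,z)}w(z)\,dz$. By \eqref{eq:local},
\begin{equation}\label{eq:K}
|K_\sigma(x,z)|\lesssim\frac\beta{(1+|x-z|)^{12}},\qquad|(K_\sigma-K_{\sigma'})(x,z)|\lesssim\frac{\beta\,\|\sigma-\sigma'\|_{x,4}}{(1+|x-z|)^{12}} .
\end{equation}
For $\sigma=\cos x_1$ the kernel is real and invariant under the symmetries of $\sigma$. Hence $\int_{\R^2}K_\sigma(x,z)\,dx$ is an even, $2\pi$-periodic function of $z_1$ with frequencies $\pm1$ only. It is a multiple of $\cos z_1$, and the multiple vanishes because $\partial_Ag(1,1)=0$. Thus
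\begin{equation}\label{eq:EL}
\int_{\R^2}K_\sigma(x,z)\,dx=0\qquad\text{for all }z\text{ and all }\sigma\in\cM .
\end{equation}

\emph{Step 2: the first variation is a divergence.} Let $\theta$ be the inverse Fourier transform of $\chi(4p)$, normalized to have integral one, and set $\tilde\phi_y=\int_{\R^2}\theta(x-y)\phi_x\,dx$. Then $\Phi(v)=\int\tilde\phi_y(v)\,dy$. Since $\theta$ removes all nonzero integer frequencies, $\tilde\phi_y(\sigma)=g(1,1)$ for all $y$ and all $\sigma\in\cM$.

Choose $\sigma_y\in\cM$ attaining $d_y$, measurably and compatibly with the periodicity of $v$. Taylor's formula and \eqref{eq:local} give
\begin{equation}\label{eq:taylor}
\Phi(v)=g(1,1)+\int d\tilde\phi_y(\sigma_y)(v-\sigma_y)\,dy+O(\beta\cD(v)).
\end{equation}
By \eqref{eq:EL} we may replace $\theta(x-y)$ by $\theta(x-y)-\theta(z-y)$ in the formula for $d\tilde\phi_y(\sigma)$. Writing $z=x+h$, we get $d\tilde\phi_y(\sigma)w=\dvg_y\big(\mathsf J(y,\sigma)w\big)$ for $w=v-\sigma_{y'}$ with any fixed $y'$, where
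\[
\mathsf J(y,\sigma)w=\int_0^1dt\iint_{\R^2\times\R^2}\theta(x+th-y)\,h\,\Re\big(\overline{K_\sigma(x,x+h)}\,w(x+h)\big)\,dx\,dh .
\]
From \eqref{eq:K},
\begin{equation}\label{eq:J}
|\mathsf J(y,\sigma)w|\lesssim\beta\|w\|_{y,4},\qquad|\mathsf J(y,\sigma)w-\mathsf J(y,\sigma')w|\lesssim\beta\|\sigma-\sigma'\|_{y,4}\|w\|_{y,4}.
\end{equation}

\emph{Step 3: $\mathsf J(y,\sigma)$ vanishes on the tangent space at $\sigma$.} It suffices to take $\sigma=\cos x_1$. For $w=i\cos z_1$ the claim holds because $K_\sigma$ is real.

The function $K_\sigma(x,x+h)\sin(x_1+h_1)$ is independent of $x_2$ and $2\pi$-periodic in $x_1$. Let $\Xi(h)$ be its mean in $x$. By reflection symmetry, $\Xi$ is odd in $h_1$ and even in $h_2$. Differentiating $g$ gives $\int h_1\Xi(h)\,dh=-\partial_\kappa g(1,1)=0$. So all first moments of $\Xi$ vanish, and its second moments vanish by parity.

Integration in $x$ against the radial function $\theta(x+th-y)$ takes the mean in $x_1$ and replaces $x_2$ by $y_2-th_2$. Therefore
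\[
\mathsf J(y,\sigma)[\sin z_1]=\int h\,\Xi(h)\,dh=0,\qquad\mathsf J(y,\sigma)[z_2\sin z_1]=\int h\,(y_2+\tfrac12h_2)\,\Xi(h)\,dh=0 .
\]

\emph{Step 4: integration by parts.} For fixed $\sigma$ and $w$, the function $y\mapsto\mathsf J(y,\sigma)w$ has Fourier support in $|p|\le\frac12$. It is reproduced by convolution with the Schwartz function $\theta_2$ whose transform is $\chi(2p)$. Since $\int\nabla\theta_2=0$, the integral in \eqref{eq:taylor} equals the average over $y$ of
\[
\int_{\R^2}\nabla\theta_2(y-y')\cdot\Big(\mathsf J(y',\sigma_y)(v-\sigma_y)-\mathsf J(y',\sigma_{y'})(v-\sigma_{y'})\Big)dy' .
\]
The expression in large brackets is
\[
\big(\mathsf J(y',\sigma_y)-\mathsf J(y',\sigma_{y'})\big)(v-\sigma_y)+\mathsf J(y',\sigma_{y'})(\sigma_{y'}-\sigma_y).
\]
Both $\|v-\sigma_y\|_{y',4}$ and $\|\sigma_y-\sigma_{y'}\|_{y',4}$ are at most $d_{y'}+(1+|y-y'|)^4d_y$. Moreover, $\sigma_{y'}-\sigma_y$ is a tangent vector at $\sigma_{y'}$, up to an error $O(\|\sigma_y-\sigma_{y'}\|_{y',4}^2)$ in $\|\cdot\|_{y',4}$. By Step 3 and \eqref{eq:J}, the expression is thus $\lesssim\beta(1+|y-y'|)^8(d_y^2+d_{y'}^2)$. Integration gives $O(\beta\cD(v))$.
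\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:stab}}\label{sec:proof}

Throughout this section we assume (A1)--(A3). We write
\[
\cF(\Delta)=\av{\Delta,W_c\Delta}+\cU(\Delta),\qquad\cU=\cN-\eps\|\cdot\|_2^2,\qquad\cU'(\Delta)=\cN'(\Delta)-\eps\Delta,
\]
and we regard $\chi_0$ and $\cC$ as Fourier multipliers.

\subsection{Projecting onto the critical circle}

For a real $m$-linear map $F$ on $L^\infty$, let $\tn F$ be the best constant in
\[
\|F(w_1,\dots,w_m)\|_{y,s_1+\dots+s_m}\le\tn F\prod_i\|w_i\|_{y,s_i},
\]
for all $y$ and all $s_i\ge0$ with $\sum s_i\le50$. This norm is submultiplicative under substitution. Apply \eqref{eq:loop1} with $\psi_i=\frac{s_i}2\log(1+c^2|x-y|^2)$ and small $c$. It shows that the term of degree $m$ in the power series of $\cN'$ has norm at most $C^m$. By Lemma \ref{lem:cov}, $\tn\cC\lesssim_b1$.

Consequently, when $\eps$ and $\|u\|_\infty$ are small, the equation
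\begin{equation}\label{eq:fix}
\Delta_u=\chi_0u-\cC\,\cU'(\Delta_u)
\end{equation}
has a unique small solution, by the contraction principle. By the method of majorants it is a power series in $u$, with terms of odd degree $m$ and norm at most $C_b^m$. Its linear term is $(1-\eps\cC)^{-1}\chi_0$. The map $u\mapsto\Delta_u$ commutes with $\cG$. With $U=\cU'(\Delta_u)$ we define, for periodic $u$,
\[
\cV(u)=\av{U,\cC U}+\cU(\Delta_u),\qquad\cE(u)=\av{u,W_cu}+\cV(u).
\]

\begin{lemma}\label{lem:red}
We have $\cF(\Delta_u)\le\cE(u)$. Conversely, if $\|\Delta\|_\infty\le\delta$ with $\delta$ and $\eps$ small depending on $b$, and if $u=\chi_0\Delta$, then
\[
\cF(\Delta)\ge\cE(u)+c_b\|\Delta-\Delta_u\|_2^2 .
\]
Moreover,
\begin{equation}\label{eq:V}
\cV(u)=-\eps\|\chi_0u\|_2^2+\cN_4(\chi_0u)+\sum_{m\ \rm odd}\Re\av{\chi_0u,F_m(u,\dots,u)},
\end{equation}
where $\tn{F_1}\lesssim_b\eps^2$, $\tn{F_3}\lesssim_b\eps$ and $\tn{F_m}\le C_b^m$.
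\end{lemma}

\begin{proof}
In Fourier space, the Cauchy--Schwarz inequality gives $W_c|\chi_0\hat u-\cC\hat U|^2\le W_c|\hat u|^2+\cC|\hat U|^2$. This is the first claim.

For the second, we may assume $\cF(\Delta)<\infty$. Let $Y=W_c\Delta+U$. By \eqref{eq:fix}, $\Delta-\Delta_u=\cC Y$. Also
\[
\av{\Delta,W_c\Delta}=\av{u,W_cu}+\av{Y-U,\cC(Y-U)} ,
\]
and \eqref{eq:Nb} gives
\[
\cU(\Delta)\ge\cU(\Delta_u)+2\Re\av{U,\cC Y}-C_b(\eps+\delta^2)\|\cC Y\|_2^2 .
\]
Add these two relations and use $\av{Y,\cC Y}\ge\|\cC Y\|_2^2/\sup\cC$.

Finally, differentiating $\cV$ and using \eqref{eq:fix} gives $d\cV(u)w=2\Re\av{\chi_0w,U}$. Integrating along the segment from $0$ to $u$ and inserting the power series of $\Delta_u$ gives \eqref{eq:V}.
\end{proof}

\subsection{The optimal profile}\label{sec:profile}

For $|\kappa-q|\le q/50$ let $\gamma(\kappa)=\cN_4(\cos\kappa x_1)$. By \eqref{eq:sym4},
\[
\gamma(\kappa)=\Lambda\big(\tfrac58\kappa^2-\tfrac9{16}q^2+o(q^2)\big)>0,\qquad\gamma=\gamma(q)=\tfrac1{16}\Lambda q^2(1+o(1)).
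\]
By \eqref{eq:V}, $\cE(A\cos\kappa x_1)$ is continuous in $(A,\kappa)$ and equals
\[
\tfrac12A^2\big(W_c(\kappa)-\eps\big)+\gamma(\kappa)A^4+O_b(\eps^2A^2+\eps A^4+A^6).
\]
Let $(A_*,\kappa_*)$ minimize it over these $\kappa$ and $0\le A\le A_0$, where $A_0=A_0(b)$ is small. Let $e_*$ be the minimum.

The choice $\kappa=q$, $A^2=\eps/4\gamma$ gives $e_*\le-\eps^2/16\gamma+O_b(\eps^3)$. Hence $A_*^2\lesssim_b\eps$ and $W_c(\kappa_*)<\eps$. Completing the square,
\[
e_*=-\frac{(\eps-W_c(\kappa_*))^2}{16\gamma(\kappa_*)}+\gamma(\kappa_*)\Big(A_*^2-\frac{\eps-W_c(\kappa_*)}{4\gamma(\kappa_*)}\Big)^2+O_b(\eps^3).
\]
Comparison with the upper bound yields $(\kappa_*-q)^2\lesssim_bW_c(\kappa_*)\lesssim_b\eps|\kappa_*-q|+\eps^2$. So $\kappa_*=q+O_b(\eps)$. The formulas for $A_*$ and $e_*$ in Theorem \ref{thm:main} follow. In particular, $(A_*,\kappa_*)$ is an interior minimum.

Let $u_*=A_*\cos\kappa_*x_1$. By covariance, $\Delta_{u_*}$ is a real, even function of $x_1$ alone that changes sign under the shift by $\pi/\kappa_*$. We call it $\Delta_*(x_1)$. Translations act analytically on $u_*$ in $L^\infty$, so $\Delta_*$ is real analytic. The power series of $\Delta_u$ gives $\|\Delta_{u_*}-u_*\|_{C^1}\lesssim_b\eps^{3/2}$. By Lemma \ref{lem:red},
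\begin{equation}\label{eq:upper}
\cF(\Delta)\le e_*\qquad\text{for all }\Delta\in\Sigma .
\end{equation}

\subsection{Extracting the leading term}

\begin{prop}\label{prop:main}
There is $\delta=\delta(b)>0$ with the following property, if $\eps_0(b)$ is small. Let $\Delta$ be periodic with $\|\Delta\|_\infty\le\delta$, and write $u=\chi_0\Delta=A_*v(\kappa_*\,\cdot)$. Then $v\in\cB$ and
\[
\cE(u)\ge e_*+c\,\eps A_*^2\,\cD(v),
\]
where $c>0$ is an absolute constant.
\end{prop}

\begin{proof}
The support of $\chi_0$ and $\kappa_*=q+O_b(\eps)$ give $v\in\cB$. Moreover, $\|v\|_\infty\le M:=C_b\delta/\sqrt\eps$, and $M\ge2$ if $\eps_0$ is small. We decompose
\[
E(v)=\frac{\cE(A_*v(\kappa_*\cdot))}{\eps A_*^2}
\]
according to \eqref{eq:V}.

\emph{The kinetic term.} By \eqref{eq:convex}, for $\frac12\le|p|\le\frac32$,
\[
\eps^{-1}W_c(\kappa_*p)=\eps^{-1}W_c(\kappa_*)+\alpha_1(|p|^2-1)+\eps^{-1}m(p)(|p|^2-1)^2 ,
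\]
where $\alpha_1\in\R$ and $1\lesssim_bm\lesssim_b1$. The first summand is $O_b(\eps)$, so it defines a local functional with constant $O_b(\eps)$.

\emph{The cutoff.} The symbol $\chi_0(\kappa_*p)-1$ vanishes near $|p|=1$, so it is a smooth multiple of $|p|^2-1$. Removing $\chi_0$ from the first two terms of \eqref{eq:V} therefore changes $E$ by a functional of type $L$, whose symbols have derivatives $\lesssim_b1$.

\emph{The quartic term.} We have $A_*^2/\eps=4(\Lambda q^2)^{-1}(1+o(1)+O_b(\sqrt\eps))$. By \eqref{eq:sym4}, the form $\eps^{-1}A_*^2\,\cN_4(v(\kappa_*\cdot))-4Q_1(v)$ has a symbol of size $o(1)+O_b(\sqrt\eps)$ at scale $\frac12$. By Section \ref{sec:symbols} it is local with a constant of this order.

\emph{The remainder.} Use $\Re\big(\overline{\chi_0u}\,F_m(u,\dots,u)\big)(x)$ as the density of the $m$-th term in \eqref{eq:V}. For $m=1,3$ its contribution to $E$ is local with constant $O_b(\eps)$. For $m\ge5$ we estimate four factors in the norm $\|\cdot\|_{x,12}$ and the other $m-3$ by $M$. This gives the constant $C_b^m(A_*M)^{m-3}$. The sum over $m\ge5$ is $O_b(\delta^2)$.

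We now apply Lemma \ref{lem:sos} to $4Q_1(v)-\|v\|_2^2$, Lemma \ref{lem:typeL} to the terms of type $L$, and Lemma \ref{lem:calib} to the local terms. We obtain $\alpha,\alpha'\in\R$ such that, for all $v\in\cB$ with $\|v\|_\infty\le M$,
\begin{equation}\label{eq:final}
E(v)=E(\cos x_1)+\cS(v)+\eps^{-1}\av{Lv,m(D)Lv}+\alpha\av{v,Lv}+\alpha'\big(\|v\|_2^2-\tfrac12\big)+\mathcal R(v),
\end{equation}
where
\[
|\mathcal R(v)|\le\big(o(1)+O_b(\sqrt\eps+\delta^2)\big)\cD(v)+C_bM\|Lv\|_2\,\cD(v)^{1/2}.
\]
The constant in \eqref{eq:final} is identified by taking $v=\cos x_1$.

Take $v=A\cos\kappa x_1$ with $(A,\kappa)$ near $(1,1)$. Then $\cS(v)$, $\|Lv\|_2^2$ and $\cD(v)$ are all $O(|A-1|^2+|\kappa-1|^2)$. But $E(A\cos\kappa x_1)$ has a local minimum at $(1,1)$, by the choice of $A_*$ and $\kappa_*$. Hence $\alpha=\alpha'=0$.

Since $\eps M^2\lesssim_b\delta^2$, we have
\[
C_bM\|Lv\|_2\,\cD(v)^{1/2}\le\tfrac1{2\eps}\av{Lv,m(D)Lv}+O_b(\delta^2)\,\cD(v).
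\]
For small $\eps$, Lemmas \ref{lem:sos} and \ref{lem:rigid} give
\[
\cS(v)+\tfrac1{2\eps}\av{Lv,m(D)Lv}\ge2c\,\cD(v)
\]
with an absolute constant $c>0$. We choose first $b_1$ and $k_0(b)$, then $\delta(b)$, and finally $\eps_0(b)$, so that the errors add up to at most $c\,\cD(v)$. Then $E(v)\ge E(\cos x_1)+c\,\cD(v)$. This is the assertion, because $\eps A_*^2E(\cos x_1)=e_*$.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:stab}]
Let $\delta\le\delta_0$ be as in Lemma \ref{lem:red} and Proposition \ref{prop:main}. Take $\eps_1,\eta,\ell_0$ from Corollary \ref{cor:small}, and require $\eps_0\le\eps_1$.

Let $\Delta$ be periodic with $\cF(\Delta)<\infty$. Passing to a sublattice does not change $\cF(\Delta)$, so we may assume that the shortest lattice vector has length at least $\ell_0$. Let $\Delta_1$ be an $\eta$-minimizer as in \eqref{eq:ek}. For $0\le\tau_c-\tau\le\eps_0$, Corollary \ref{cor:small} gives $\|\Delta_1\|_\infty\le\delta$.

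If $\tau=\tau_c$, Proposition \ref{prop:small} gives $\cF(\Delta)\ge c\|\Delta_1\|_6^6+\eta\|\Delta-\Delta_1\|_1$. This is positive unless $\Delta=0$. As $\cF$ increases with $\tau$, part (i) of Theorem \ref{thm:main} follows.

Under (A3), write $u=\chi_0\Delta_1=A_*v(\kappa_*\cdot)$. By \eqref{eq:ek}, Lemma \ref{lem:red} and Proposition \ref{prop:main},
\begin{equation}\label{eq:end}
\cF(\Delta)\ge e_*+c\,\eps A_*^2\,\cD(v)+c_b\|\Delta_1-\Delta_u\|_2^2+\eta\|\Delta-\Delta_1\|_1 .
\end{equation}
In particular, $\cF(\Delta)\ge e_*$. Equality forces $\Delta=\Delta_1=\Delta_u$ and $v\in\cM$, that is, $\Delta\in\Sigma$. Conversely, every element of $\Sigma$ has energy $e_*$, by \eqref{eq:upper}. Being a minimizer, it solves \eqref{eq:BdG}. Together with Section \ref{sec:profile}, this proves part (ii).

Finally, the map $u\mapsto\Delta_u$ is Lipschitz in each norm $\|\cdot\|_{y,4}$, by the bounds on its power series. Hence
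\[
\mathfrak d_y(\Delta)\lesssim_bd_{\kappa_*y}(v)+\|\Delta_1-\Delta_u\|_{L^2(B_1(y))}+\min\big\{1,\|\Delta-\Delta_1\|_{L^1(B_1(y))}\big\}.
\]
Squaring, averaging over $y$ and using \eqref{eq:end} gives \eqref{eq:stab}.
\end{proof}

\appendix

\section{Derivation of the free energy}\label{app}

We recall the standard formal computation that leads to \eqref{eq:F}. It serves as motivation only, and the proofs use nothing but \eqref{eq:F}--\eqref{eq:N}. For background on the BCS functional see \cite{HS}.

A BCS state of two spin species is an operator
\[
0\le\Gamma=\begin{pmatrix}\gamma_\uparrow&\alpha\\ \alpha^*&1-\overline{\gamma_\downarrow}\end{pmatrix}\le1 .
\]
With a contact attraction of strength $g$, at temperature $T=1/(2\pi)$, its free energy is
\[
\Tr(\fh-b)\gamma_\uparrow+\Tr(\fh+b)\gamma_\downarrow+T\Tr\big[\Gamma\log\Gamma+(1-\Gamma)\log(1-\Gamma)\big]-g\int|\alpha(x,x)|^2dx .
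\]
Write $-g|\alpha|^2=\min_\Delta\big(|\Delta|^2/g+2\Re\overline\Delta\alpha\big)$ and minimize over $\Gamma$ first. The optimal state is $\Gamma=(1+e^{(H_\Delta-b)/T})^{-1}$. Relative to the normal state, its free energy is
\[
\frac{\|\Delta\|_2^2}g-T\sum_{n\in\Z}\Tr\log\big(1-R_0(z_n)\hD\big).
\]
Divide by the density of states $k/(2\pi)$. The terms of odd order in $\Delta$ vanish, and those of order four and higher add up to $\cN(\Delta)$. The quadratic term is
\[
\frac{2\pi}{kg}\|\Delta\|_2^2-\iint\nu(x-y)\overline{\Delta(x)}\Delta(y)=\av{\Delta,W(D)\Delta},\qquad\tau=\frac{2\pi}{kg}-\int\nu .
\]
The only divergent quantity is $\int\nu$. One removes an ultraviolet cutoff while letting $g\to0$ with $\tau$ fixed. As $k\to\infty$ one finds $\tau=\log(T/T_c)+\Re\psi(\frac12+ib)-\psi(\frac12)$, where $\psi$ is the digamma function and $T_c$ is the critical temperature at zero field. The point $(b,\tau)=(b_*,0)$ thus corresponds to $T\approx0.56\,T_c$.

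\end{document}
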